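\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathbb G}
\newcommand{\teta}{\tilde\eta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\REF}{\operatorname{\bf REFINE}}

\title{Convergence and Instance Optimality of Adaptive Finite Element
Methods with D\"orfler Marking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
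\maketitle

\begin{abstract}
We prove that the standard adaptive finite element method with D\"orfler
marking is instance optimal: its total error is no larger than the best total
error on any bisection mesh that has fewer elements by a fixed factor. This
holds for every marking parameter in $(0,1)$, in every dimension, for every
polynomial degree, and without coarsening or a fine initial mesh. The analysis
covers lower order perturbations, not necessarily small, of a linear symmetric
elliptic problem. We apply it to nonsymmetric and indefinite equations,
semilinear equations, and eigenvalue problems with a Coulomb potential. For
problems that are not coercive, a bounded number of steps may have to be
excluded; marking one more element per step avoids this.
\end{abstract}

\section{Introduction}

This paper concerns the adaptive finite element method (AFEM) with residual
estimator, D\"orfler marking \cite{Dor} and bisection, applied to second order
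elliptic problems with a linear symmetric principal part. He and Zhou
\cite[Theorems 3.3 and 3.4]{HZ} treated such problems by a perturbation
argument. They showed that AFEM contracts and attains every algebraic rate that
the solution allows, provided that the initial mesh is fine and that the
marking parameter $\theta$ is below a threshold. We remove both restrictions
and strengthen the conclusion to \emph{instance optimality}. For each
$\theta\in(0,1)$ there is a constant $C$ such that the adaptive meshes $\T_k$,
solutions $u_k$ and estimators $\eta_k$ satisfy
\begin{equation}\label{intro}
\#\T_k\ge C\,\#\T\quad\Longrightarrow\quad
\|u-u_k\|_a^2+\eta_k^2\le
\inf_{v\in S(\T)}\big(\|u-v\|_a^2+\osc^2(v,g;\T)\big)
\end{equation}
for \emph{every} conforming bisection mesh $\T$. Here $S(\T)$ is the finite
element space and $\osc$ is the usual oscillation. No approximation class
appears, and for linear problems $C$ does not depend on the load. If the
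discrete problems are not uniformly stable, then (\ref{intro}) is proved for
all but a bounded number of steps. The precise statement is
Theorem~\ref{thm-main}.

Optimal algebraic rates were first obtained by Binev, Dahmen and DeVore
\cite{BDD} with a coarsening step, and then by Stevenson \cite{Ste07} and
Casc\'on, Kreuzer, Nochetto and Siebert \cite{CKNS} without coarsening, for
small $\theta$. Still for small $\theta$, they are known for eigenvalue
problems on fine initial meshes \cite{DXZ}, for coercive nonsymmetric and some
nonlinear problems on arbitrary initial meshes \cite{FFP}, and for uniformly
inf-sup stable problems \cite{Fei}. Bespalov, Haberl and Praetorius \cite{BHP}
allowed coarse initial meshes for compactly perturbed problems, under a
condition on the limit of the discrete spaces that can be enforced by extra
marking. Diening and Kreuzer \cite{DK} showed that the threshold for $\theta$
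cannot be removed within the axioms of \cite{CFPP}. Recently, Diening and Storn
\cite{DS} proved optimal rates for Poisson's equation for all
$\theta\in(0,1)$. Instance optimality without coarsening was established by
Diening, Kreuzer and Stevenson \cite{DKS} for Poisson's equation in two
dimensions and a modified maximum marking; see \cite{IP,KS} for extensions. For
the unmodified maximum marking, Li \cite{Li} proved optimal rates in any
dimension. As far as we know, instance optimality of D\"orfler marking has not
been proved before, even for Poisson's equation in the plane with small
$\theta$.

Our proof has three parts. First, we compare $\T_k$ with the part of a
competing mesh that the algorithm itself creates during the next $m$ steps,
where $m$ is fixed. Every bisection in the competing mesh is then charged at
most $m$ times. This rests on a variant of the lower diamond estimate of
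\cite{DKS}. Second, to allow all $\theta$, we use the notion of estimator
concentration from \cite{DS}. It was verified there for the Laplacian by means
of fractional Sobolev spaces. We give a different proof, which admits variable
and discontinuous coefficients. Third, we show that a lower order perturbation
of any size changes the indicators appreciably only on a fixed finite set of
coarse simplices. Each of these is marked at most once, which is why neither a
fine initial mesh nor quasi-orthogonality is needed.

Section 2 recalls known facts on the symmetric problem and proves the new
estimates for it. Section 3 contains the general framework and the main
theorems. Section 4 applies them to the three problems of \cite{HZ}, and shows
that the same counting argument makes the algorithm of \cite{Li} instance
optimal.

\section{Adaptive FEM for the symmetric problem}

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polytopic Lipschitz
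domain. We write $\|\cdot\|_{0,\omega}$ for the norm of $L^2(\omega)$, omit
$\omega$ if it is $\Omega$, and extend functions in $H^1_0(\Omega)$ by zero.
In this section, $A\lesssim B$ means $A\le CB$ with $C$ depending only on
$\Omega$ and on the data $\T_0$, $\mathbf A$, $n$, $b$ introduced below.
We write $A\simeq B$ if $A\lesssim B\lesssim A$.

\subsection{The boundary value problem and its meshes}

Let $\T_0$ be a conforming simplicial mesh of $\Omega$. As in \cite{HZ}, we
assume that it is labelled so that condition (b) of \cite[Section 4]{Ste08}
holds. Its mesh size is arbitrary. Let $\mathbf A$ be a symmetric, uniformly
positive definite matrix field that is Lipschitz on each element of $\T_0$, and
set
\[
Lv=-\nabla\cdot(\mathbf A\nabla v),\qquad a(v,w)=(\mathbf A\nabla v,\nabla w),
\qquad \|v\|_a=a(v,v)^{1/2}.
\]
The compact operator $K:L^2(\Omega)\to H^1_0(\Omega)$ is defined by
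$a(Kg,v)=(g,v)$ for all $v\in H^1_0(\Omega)$.

Let $\mathbb T$ be the set of conforming refinements of $\T_0$ by newest vertex
bisection. We write $\T\preceq\T'$ if $\T'$ refines $\T$. The space
$S(\T)\subset H^1_0(\Omega)$ consists of the continuous piecewise polynomials
of degree at most $n$, where $n\ge1$, and $P_\T$ is the $a$-orthogonal
projection onto it. Elements are closed. For $\tau\in\T$, let
$h_\tau=|\tau|^{1/d}$, let $\gen(\tau)$ be the generation of $\tau$, and let
$\omega_\tau$ be the union of the elements that touch $\tau$. The finite set of
all simplices of generation at most $j$ is denoted by $\G_j$. Finally,
$\REF(\T,\M)$ is the coarsest conforming refinement of $\T$ in which every
element of $\M$ is bisected. We use the following facts.

\begin{itemize}
\item[(R1)] The meshes are uniformly shape regular, and
$\diam\tau\simeq h_\tau\simeq2^{-\gen(\tau)/d}$. The patch $\omega_\tau$
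consists of boundedly many elements, each of size $\simeq h_\tau$. Moreover,
\begin{equation}\label{growth}
h_{\tau'}\lesssim h_\tau+\dist(\tau,\tau')\qquad\forall\tau,\tau'\in\T .
\end{equation}
Indeed, if $\tau\cap\tau'=\emptyset$, the sum of the hat functions at the
vertices of $\tau'$ is $1$ on $\tau'$ and $0$ on $\tau$. Its Lipschitz constant
is $\lesssim h_{\tau'}^{-1}$, because $\Omega$ is a Lipschitz domain.

\item[(R2)] For every $\tau'\in\REF(\T,\M)\setminus\T$ there is $\tau\in\M$
with $\gen(\tau')\le\gen(\tau)+1$ and $\dist(\tau,\tau')\lesssim h_{\tau'}$
\cite[Theorems 5.1 and 5.2]{Ste08}.

\item[(R3)] Fix $b\ge1$, and let $\T_{k+1}$ be the coarsest conforming
refinement of $\T_k$ in which the elements of $\M_k\subset\T_k$ are bisected
$b$ times. Then $\#\T_N-\#\T_0\lesssim\sum_{k<N}\#\M_k$ for all $N$
\cite{BDD,Ste08}.

\item[(R4)] Let $\B(\T)$ be the set of simplices that are bisected on the way
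from $\T_0$ to $\T$, so that $\#\B(\T)=\#\T-\#\T_0$. For $\T,\T'\in\mathbb T$
there are meshes $\T\vee\T'$ and $\T\wedge\T'$ in $\mathbb T$ with
\[
\B(\T\vee\T')=\B(\T)\cup\B(\T'),\qquad \B(\T\wedge\T')=\B(\T)\cap\B(\T').
\]
Every element of $\T\wedge\T'$ belongs to $\T$ or to $\T'$.
\end{itemize}
The mesh $\T\vee\T'$ is the overlay of \cite{Ste07,CKNS}. To see that
$\T\wedge\T'$ is conforming, take two of its elements $\tau\in\T$ and
$\tau'\in\T'$. As $\tau'$ is a union of elements of $\T$, the convex set
$\tau\cap\tau'$ is a union of faces of $\tau$. Hence it is empty or a single
face of $\tau$. The same holds with $\tau$ and $\tau'$ exchanged.

\subsection{Error estimators}

For $v\in S(\T)$, $g\in L^2(\Omega)$ and $\U\subset\T$, define
\[
\eta^2(v,g;\U)=\sum_{\tau\in\U}\Big(h_\tau^2\|g-Lv\|_{0,\tau}^2
+h_\tau\|[[\mathbf A\nabla v]]\cdot\nu\|_{0,\partial\tau\cap\Omega}^2\Big),
\]
where $[[\cdot]]$ is the jump and $\nu$ is a unit normal. This is the square of
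a seminorm in $(v,g)$. The term for $\tau$ depends on $v$, $g$ and $\tau$, but
not on the rest of the mesh. The oscillation $\osc(v,g;\U)$ is obtained by
subtracting from both residuals their $L^2$-projections onto polynomials of
degree $n-1$, on each element and each side. The following properties are
standard \cite[Section 3]{CKNS}. Let $\T\preceq\T'$ and $v\in S(\T)$.

\begin{itemize}
\item[(E1)] $\eta(v,0;\{\tau\})\lesssim\|\nabla v\|_{0,\omega_\tau}$. Hence
$\eta(v,g;\T)\lesssim\|v\|_a+\|g\|_0$.

\item[(E2)] If $\U\subset\T\setminus\T'$ and $\U'\subset\T'$ consists of
descendants of elements of $\U$, then
$\eta(v,g;\U')\le\varrho\,\eta(v,g;\U)$ with $\varrho=2^{-1/(2d)}$.

\item[(E3)] There is a linear operator $\Pi:S(\T')\to S(\T)$ such that, for all
$e\in S(\T')$, we have $\|\Pi e\|_a\lesssim\|e\|_a$, the function $e-\Pi e$
vanishes on the elements of $\T\cap\T'$, and
\[
|(g,e-\Pi e)-a(v,e-\Pi e)|\lesssim\eta(v,g;\T\setminus\T')\,\|e\|_a .
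\]
\end{itemize}
In (E3) one takes the Scott--Zhang operator \cite{SZ} and, at interior nodes
that lie in an element of $\T\cap\T'$, averages within that element.

Given $g\in L^2(\Omega)$ and $u=Kg$, we put
\[
\teta(\T)=\eta(P_\T u,g;\T),\qquad
\E(\T)=\inf_{v\in S(\T)}\big(\|u-v\|_a^2+\osc^2(v,g;\T)\big)^{1/2}.
\]
Thus $\E(\T)$ is the best total error on $\T$. We recall the a posteriori
bounds, quasi-monotonicity and the contraction property from \cite{CKNS}.

\begin{theorem}\label{thm-known}
There is $C_{\rm mon}\ge1$ such that, for $\T\preceq\T'$,
\begin{equation}\label{known}
\|u-P_\T u\|_a\lesssim\teta(\T)\simeq\E(\T),\qquad
\teta(\T')\le C_{\rm mon}\,\teta(\T).
\end{equation}
For each $\tilde\theta\in(0,1]$ there are $\gamma>0$ and $\xi\in(0,1)$,
independent of $g$, such that
$\Delta(\T)=\|u-P_\T u\|_a^2+\gamma\teta^2(\T)$ satisfies
$\Delta(\T')\le\xi^2\Delta(\T)$ whenever
$\eta(P_\T u,g;\T\setminus\T')\ge\tilde\theta\,\teta(\T)$.
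\end{theorem}

The next lemma is a variant of the lower diamond estimate of \cite{DKS}.

\begin{lemma}\label{lem-meet}
There is a constant $C_\wedge$ such that
$\teta(\T\wedge\T')\le C_\wedge\big(\teta(\T)+\teta(\T')\big)$ for all
$\T,\T'\in\mathbb T$.
\end{lemma}

\begin{proof}
Let $\T''=\T\wedge\T'$. Veeser \cite{Vee} proved that
\[
\inf_{v\in S(\T'')}\|\nabla(u-v)\|_0^2\lesssim
\sum_{\tau\in\T''}\ \inf_{p\in\mathbb P_n}\|\nabla(u-p)\|_{0,\tau}^2
\]
for $u\in H^1_0(\Omega)$ on shape regular meshes with face-connected stars,
and meshes of Lipschitz domains have this property. Each $\tau\in\T''$ belongs
to $\T$ or $\T'$, so
\[
\|u-P_{\T''}u\|_a\lesssim\|u-P_\T u\|_a+\|u-P_{\T'}u\|_a
\lesssim\teta(\T)+\teta(\T').
\]
By (E1) on the mesh $\T$,
\[
\eta(P_{\T''}u,g;\T''\cap\T)\le\teta(\T)+C\|P_\T u-P_{\T''}u\|_a
\lesssim\teta(\T)+\teta(\T').
\]
The same bound holds on $\T''\cap\T'$, and the two sets cover $\T''$.
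\end{proof}

\subsection{Concentration of the estimator}

We first show that the indicators decay geometrically with the number of
bisections that separate an element from a given coarser mesh.

\begin{lemma}\label{lem-depth}
Let $\T^0\preceq\T$ and $\T^{j+1}=\REF(\T^j,\T^j\setminus\T)$ for $j\ge0$.
Suppose that $\psi\in H^1_0(\Omega)$ and $g\in L^2(\Omega)$ satisfy
$a(\psi,v)=(g,v)$ for all $v\in S(\T)$ that vanish on the elements of
$\T^0\cap\T$. Then
\[
\eta(P_\T\psi,g;\T\setminus\T^j)\lesssim q^j\big(\|\psi\|_a+\|g\|_0\big),
\]
where $q\in(0,1)$ depends only on the data.
\end{lemma}

\begin{proof}
By induction, $\T^j\preceq\T^{j+1}\preceq\T$. Set $z=P_\T\psi$,
$z_j=P_{\T^j}\psi$, $e_j=z-z_j$ and $\mu_j=\eta(z_j,g;\T^j\setminus\T)$. Let
$\Pi$ be the operator in (E3) for the pair $\T^j\preceq\T$. Then $e_j-\Pi e_j$
vanishes on the elements of $\T^j\cap\T\supset\T^0\cap\T$, and therefore
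\[
\|e_j\|_a^2=a(\psi-z_j,e_j-\Pi e_j)=(g,e_j-\Pi e_j)-a(z_j,e_j-\Pi e_j)
\lesssim\mu_j\|e_j\|_a .
\]
Thus $\|e_j\|_a\lesssim\mu_j$. Each element of $\T^{j+1}\setminus\T$ is a proper
descendant of an element of $\T^j\setminus\T$. So (E1) and (E2) give
$\mu_{j+1}\le\varrho\mu_j+C\|z_{j+1}-z_j\|_a$. By Young's inequality and
orthogonality,
\[
\mu_{j+1}^2\le\varrho\mu_j^2+C'\big(\|e_j\|_a^2-\|e_{j+1}\|_a^2\big).
\]
The quantity $\Phi_j=\mu_j^2+C'\|e_j\|_a^2\simeq\mu_j^2$ therefore satisfies
\[
\Phi_{j+1}\le\Phi_j-(1-\varrho)\mu_j^2\le q^2\Phi_j
\]
for some $q<1$. Also $\Phi_0^{1/2}\lesssim\|\psi\|_a+\|g\|_0$ by (E1). Finally,
the elements of $\T\setminus\T^j$ descend from elements of $\T^j\setminus\T$,
so that $\eta(z,g;\T\setminus\T^j)\le\mu_j+C\|e_j\|_a\lesssim\Phi_j^{1/2}$.
\end{proof}

\begin{corollary}\label{cor-coarse}
For all $\T\in\mathbb T$, $r\in L^2(\Omega)$ and $j\ge0$,
\[
\eta(P_\T Kr,r;\T\setminus\G_j)\lesssim q^j\|r\|_0 .
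\]
\end{corollary}

\begin{proof}
Take $\T^0=\T_0$, $\psi=Kr$ and $g=r$. By (R2), $\T^j\subset\G_j$.
\end{proof}

Lemma~\ref{lem-depth} says nothing about the elements of a mesh that is
strongly graded towards a point. For these we use Widman's hole-filling
technique \cite{Wid}. For $\R\subset\T$, let $\Omega_\R$ be the union of the
elements of $\R$.

\begin{lemma}\label{lem-annuli}
There are constants $\beta\ge4$, $\sigma\in(0,1)$ and $r_\Omega>0$ with the
following property. Let $\R\subset\T$, let $\phi\in H^1_0(\Omega)$ vanish
outside $\Omega_\R$, and let $z=P_\T\phi$. For $x\in\Omega_\R$ and $r>0$ put
\[
D_i=D_i(x,r)=\{y\in\mathbb R^d:\ \beta^{-i}r<|y-x|<\beta^ir\}.
\]
If $D_m\cap\Omega_\R=\emptyset$ and $\beta^mr\le r_\Omega$, then
$\|\nabla z\|_{0,D_i}^2\le\sigma\|\nabla z\|_{0,D_{i+1}}^2$ for $1\le i<m$.
\end{lemma}

\begin{proof}
Let $r_-=\beta^{-i-1}r$ and $r_+=\beta^ir$. An element of $\R$ that contains
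$x$ is connected and misses $D_{i+1}$, so its diameter is at most $2r_-$. By
(\ref{growth}), any patch that contains a point $y$ has diameter
$\lesssim\max(r_-,|y-x|)$. Hence there is $\alpha\ge4$, depending only on the
data, such that $\max(r_-,|y-x|)$ varies by a factor of at most $\alpha$ on
each patch. We take $\beta=\alpha^4$ and set
\[
s=\alpha^2r_-,\qquad t=\alpha^2r_+,\qquad H=D_{i+1}\setminus D_i .
\]

For $\rho\in\{s,t\}$, let $\chi_\rho$ equal $1$ on the ball $B(x,\rho)$, vanish
outside $B(x,2\rho)$, and satisfy $0\le\chi_\rho\le1$ and
$|\nabla\chi_\rho|\le1/\rho$. The shell $\Sigma_\rho=\{\rho<|y-x|<4\rho\}$ lies
in $H$. Let $c_\rho$ be the mean of $z$ over $\Sigma_\rho$ if
$B(x,2\rho)\subset\Omega$, and let $c_\rho=0$ otherwise. In both cases
$\chi_\rho(z-c_\rho)\in H^1_0(\Omega)$ and
\begin{equation}\label{poincare}
\|z-c_\rho\|_{0,\Sigma_\rho}\lesssim\rho\|\nabla z\|_{0,\Sigma_\rho}.
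\end{equation}
In the first case this is Poincar\'e's inequality. In the second case
$B(x,2\rho)$ contains a point of $\partial\Omega$. If $r_\Omega$ is small
enough, an exterior cone at that point crosses $\Sigma_\rho$. Then $z$ vanishes
on a fixed fraction of $\Sigma_\rho$, and (\ref{poincare}) holds again.

Define $\tilde v=\chi_t(z-c_t)-\chi_s(z-c_s)$, and let $v\in S(\T)$ be its
Scott--Zhang interpolant. By (\ref{poincare}),
$\|\nabla\tilde v\|_{0,H}\lesssim\|\nabla z\|_{0,H}$. Each $\tau\in\T$ is of one
of three kinds.
\begin{enumerate}
\item[(i)] The patch $\omega_\tau$ lies in $\{|y-x|<s\}$ or in $\{|y-x|>2t\}$.
Then $\tilde v$ is constant on $\omega_\tau$, and $\nabla v=0$ on $\tau$.
\item[(ii)] The patch lies in $\{2s<|y-x|<t\}$. Then $\tilde v=z-c_t$ on
$\omega_\tau$, and $\nabla v=\nabla z$ on $\tau$.
\item[(iii)] The patch meets $\{\rho\le|y-x|\le2\rho\}$ for $\rho=s$ or
$\rho=t$. Then $\omega_\tau\subset\{\rho/\alpha\le|y-x|\le2\alpha\rho\}\subset H$,
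and $\|\nabla v\|_{0,\tau}\lesssim\|\nabla\tilde v\|_{0,\omega_\tau}$.
\end{enumerate}
Elements of the last two kinds lie in $D_{i+1}$. So all elements of $\R$ are of
the first kind, and $a(z,v)=a(\phi,v)=0$. Every element that meets $D_i$ is of
the second kind. Splitting $a(z,v)$ according to the three kinds, we obtain
\[
\|\nabla z\|_{0,D_i}^2\lesssim\|\nabla z\|_{0,H}\|\nabla\tilde v\|_{0,H}
\le C\big(\|\nabla z\|_{0,D_{i+1}}^2-\|\nabla z\|_{0,D_i}^2\big),
\]
and the assertion follows by rearranging.
\end{proof}

The following count is familiar from well-separated pair decompositions
\cite{CK,HM}.

\begin{lemma}\label{lem-count}
Let $X\subset\mathbb R^d$ be finite, $M\ge1$ and $\T\in\mathbb T$. There are at
most $C(M)\,\#X$ elements $\tau\in\T$ for which some $p,p'\in X$ satisfy
\[
\dist(p,\tau)\le Mh_\tau,\qquad\dist(p',\tau)\le Mh_\tau,\qquad
|p-p'|\ge h_\tau/M .
\]
\end{lemma}

\begin{proof}
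Enumerate $X$ so that each $p_i$ with $i\ge2$ is a point of $X$ farthest from
$\{p_1,\dots,p_{i-1}\}$. Call this distance $\delta_i$, and put
$\delta_1=\infty$. The sequence $(\delta_i)$ is nonincreasing. Given $\tau$,
$p$ and $p'$ as above, let $t=h_\tau/(4M)$ and let $I$ be the largest index with
$\delta_I>t$. Every point of $X$ is within distance $t$ of
$\{p_1,\dots,p_I\}$. Applying this to $p$ and $p'$, we find two distinct points
$p_{i'}$, $p_i$ with $i'<i\le I$, both within distance $Mh_\tau+t$ of $\tau$.
Then $t<\delta_i\le|p_i-p_{i'}|\le C(M)h_\tau$. Consequently
$\tau\subset B(p_i,C(M)\delta_i)$ and $|\tau|\ge\delta_i^d/C(M)$. Comparing
volumes, each index $i\ge2$ arises from at most $C(M)$ elements.
\end{proof}

For the Laplacian, and with $\#\hat\T-\#\T$ in place of
$\#(\T\setminus\hat\T)$, an estimate of the following kind is due to Diening
and Storn \cite{DS}.

\begin{theorem}\label{thm-conc}
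For each $\delta>0$ there is $C_\delta$, independent of $g$, such that for all
$\T\preceq\hat\T$ there is a set $\cS\subset\T$ with
\[
\#\cS\le C_\delta\,\#(\T\setminus\hat\T),\qquad
\eta(P_\T u,g;\T\setminus\cS)\le\teta(\hat\T)+\delta\,\teta(\T).
\]
\end{theorem}

\begin{proof}
Let $\R=\T\setminus\hat\T$. We may assume that $\R\ne\emptyset$.

\emph{Step 1: reduction to a locally supported function.} Put
$w=P_{\hat\T}u-P_\T u$ and $\phi=w-\Pi w$, with $\Pi$ from (E3). Then $\phi$
vanishes outside $\Omega_\R$, and
$\|\phi\|_a\lesssim\|w\|_a\le\|u-P_\T u\|_a\lesssim\teta(\T)$. Since
$P_\T w=0$, the function $z=P_\T\phi$ equals $-\Pi w$. Thus
$P_\T u=P_{\hat\T}u-\phi+z$. If no element of $\U\subset\T$ touches
$\Omega_\R$, it follows that
\[
\eta(P_\T u,g;\U)\le\teta(\hat\T)+\eta(z,0;\U).
\]
We put into $\cS$ the $\lesssim\#\R$ elements that touch $\Omega_\R$. It now
suffices to find, for a given $\varepsilon>0$, a set $\cS'\subset\T$ with
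\begin{equation}\label{goal}
\#\cS'\le C(\varepsilon)\,\#\R,\qquad
\eta(z,0;\T\setminus\cS')\le2\varepsilon\|\phi\|_a .
\end{equation}

\emph{Step 2: elements far from $\Omega_\R$.} Starting from $\T_0$, apply
$\REF$ to one element that properly contains an element of $\R$, and repeat as
long as there is such an element. This produces a mesh $\T^0\preceq\T$ with
$\R\subset\T^0$. Lemma~\ref{lem-depth} applies with $\psi=\phi$ and zero source.
We fix $j=j(\varepsilon)$ so that
\[
\eta(z,0;\T\setminus\T^j)\le\varepsilon\|\phi\|_a .
\]
Below, $C_j$ denotes constants that may depend on $j$. By (R1) and (R2), an
element $\tau'$ that is created when $\tau$ is marked satisfies
$\dist(\tau',\Omega_\R)\lesssim h_{\tau'}+\dist(\tau,\Omega_\R)$ and
$h_\tau\lesssim h_{\tau'}$. The elements marked to build $\T^0$ all meet
$\Omega_\R$. Hence $\dist(\tau,\Omega_\R)\lesssim h_\tau$ for $\tau\in\T^0$, and
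by induction
\begin{equation}\label{near}
\dist(\tau,\Omega_\R)\le C_jh_\tau\qquad\forall\tau\in\T^j .
\end{equation}

\emph{Step 3: free elements.} For $\tau\in\T\cap\T^j$, let $x_\tau$ be a point
of $\Omega_\R$ closest to $\tau$, and write $D_i(\tau)=D_i(x_\tau,h_\tau)$.
Given a large integer $m$, call $\tau$ \emph{free} if
$D_m(\tau)\cap\Omega_\R=\emptyset$ and $\beta^mh_\tau\le r_\Omega$.

Let $\tau$ be free. An element of $\R$ containing $x_\tau$ has diameter at most
$2\beta^{-m}h_\tau$. So (R1) gives
$h_\tau\lesssim\beta^{-m}h_\tau+\dist(x_\tau,\omega_\tau)$, and
$\dist(x_\tau,\omega_\tau)\gtrsim h_\tau$ if $m$ is large. Together with
(\ref{near}), this shows that $\omega_\tau\subset D_{i_0}(\tau)$ for an index
$i_0\ge1$ that depends on $j$ but not on $m$. For $m>i_0$, (E1) and
Lemma~\ref{lem-annuli} yield
\begin{equation}\label{free}
\eta^2(z,0;\{\tau\})\lesssim\sigma^{m-1-i_0}\|\nabla z\|_{0,D_{m-1}(\tau)}^2 .
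\end{equation}

We claim that any point $y$ lies in $D_{m-1}(\tau)$ for at most $C_jm$ free
elements $\tau$. For each such $\tau$ we have
$\beta^{-m}h_\tau\le\dist(y,\Omega_\R)\le\beta^mh_\tau$, because $D_m(\tau)$
misses $\Omega_\R$. So $h_\tau$ lies in one of $\lesssim m$ intervals $[r,2r]$
determined by $y$. If $\tau$ and $\tau'$ are two such elements with sizes in
the same interval, then
\[
|x_\tau-x_{\tau'}|<3\beta^{m-1}h_\tau<\beta^mh_\tau .
\]
Since $\tau$ is free, this forces $|x_\tau-x_{\tau'}|\le\beta^{-m}h_\tau$. By
(\ref{near}), $\tau'\subset B(x_\tau,C_jh_\tau)$, and a comparison of volumes
leaves at most $C_j$ choices for $\tau'$. This proves the claim.

Summing (\ref{free}), we get
$\sum_{\tau\text{ free}}\eta^2(z,0;\{\tau\})\le C_jm\sigma^m\|\phi\|_a^2$. We
fix $m=m(\varepsilon)$ so large that $C_jm\sigma^m\le\varepsilon^2$. The set
$\cS'$ of elements of $\T\cap\T^j$ that are not free then satisfies the second
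inequality in (\ref{goal}).

\emph{Step 4: the size of $\cS'$.} At most $|\Omega|(\beta^m/r_\Omega)^d$
elements satisfy $\beta^mh_\tau>r_\Omega$. For any other $\tau\in\cS'$ there is
a point $y\in\Omega_\R\cap D_m(\tau)$. Choose $\tau_1,\tau_2\in\R$ containing
$x_\tau$ and $y$, respectively. By (\ref{near}) and (\ref{growth}), all
vertices of $\tau_1$ and $\tau_2$ are within distance $C(j,m)h_\tau$ of $\tau$.
Their convex hull contains $x_\tau$ and $y$, so two of them are more than
$\beta^{-m}h_\tau$ apart. Lemma~\ref{lem-count}, with $X$ the set of vertices of
the elements of $\R$, bounds the number of these $\tau$ by $C(j,m)\,\#\R$. As
$\#\R\ge1$, this proves (\ref{goal}).
\end{proof}

\section{The general framework}

Following \cite{HZ}, we consider a function $u\in H^1_0(\Omega)$ and
approximations $u_k\in S(\T_k)$ with
\begin{align}
a(u,v)+(Vu,v)&=(\ell u,v)&&\forall v\in H^1_0(\Omega),\label{cont}\\
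a(u_k,v)+(Vu_k,v)&=(\ell_ku_k,v)&&\forall v\in S(\T_k),\label{disc}
\end{align}
where $V$, $\ell$ and $\ell_k$ take values in $L^2(\Omega)$ and $\ell$,
$\ell_k$ may be nonlinear. With $P_k=P_{\T_k}$ and
\[
g=\ell u-Vu,\qquad g_k=\ell_ku_k-Vu_k,
\]
these equations read $u=Kg$ and $u_k=P_kKg_k$. From now on, $\teta(\T)$ and
$\E(\T)$ refer to this pair $(u,g)$.

\subsection{The adaptive algorithm}

For $\U\subset\T_k$ we set
\[
\eta_k(\U)=\eta(u_k,g_k;\U),\qquad\teta_k(\U)=\eta(P_ku,g;\U),
\]
and we abbreviate $\eta_k=\eta_k(\T_k)$ and $\teta_k=\teta_k(\T_k)$. The first
quantity is the computable residual estimator. The second is used only in the
analysis.

\medskip\noindent{\bf Algorithm D.} Fix $\theta\in(0,1)$ and
$C_{\rm mark}\ge1$. For $k=0,1,2,\dots$:
\begin{enumerate}
\item Compute a solution $u_k$ of (\ref{disc}) and its indicators. Stop if
$\eta_k=0$.
\item Choose $\M_k\subset\T_k$ with $\eta_k(\M_k)\ge\theta\eta_k$, such that
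$\#\M_k\le C_{\rm mark}\#\cS$ for every $\cS\subset\T_k$ with
$\eta_k(\cS)\ge\theta\eta_k$.
\item Construct $\T_{k+1}$ from $\T_k$ and $\M_k$ as in (R3).
\end{enumerate}
If the algorithm stops, we continue the sequences constantly, with empty marked
sets. Our only hypothesis is that, for some $\Lambda<\infty$,
\begin{equation}\tag{A}\label{A}
\|g-g_k\|_0\le\Lambda\eta_k\qquad\forall k\ge0 .
\end{equation}
The constant $\Lambda$ need not be small. In the applications, (\ref{A})
follows from the stability of the continuous problem. When the discrete
problems are uniformly stable too, one has in addition
\begin{equation}\tag{B}\label{B}
\|g-g_k\|_0\le\Lambda\|u-P_ku\|_a\qquad\forall k\ge0 .
\end{equation}
In this section constants may also depend on $\theta$, $C_{\rm mark}$ and
$\Lambda$, but on nothing else. Let $\vartheta=\sqrt{1-\theta^2}$.

\begin{lemma}\label{lem-pert}
Assume (\ref{A}). There are $C_1\ge1$ and $J\in\mathbb N$ such that, for all
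$k$,
\begin{align}
\|u-u_k\|_a+\teta_k&\le C_1\eta_k,\label{pert1}\\
|\eta_k(\U)-\teta_k(\U)|&\le\tfrac12\min(\theta,\vartheta)\,\eta_k
\qquad\forall\,\U\subset\T_k\setminus\G_J .\label{pert2}
\end{align}
If (\ref{B}) holds, then also $\eta_k\lesssim\teta_k$.
\end{lemma}

\begin{proof}
Let $r_k=g-g_k$. Then $P_ku-u_k=P_kKr_k$, so
\[
|\eta_k(\U)-\teta_k(\U)|\le\eta(P_kKr_k,r_k;\U)\qquad\forall\,\U\subset\T_k .
\]
By (E1) this gives $|\eta_k-\teta_k|\lesssim\|r_k\|_0$, and by (\ref{known}) we
have $\|u-u_k\|_a\lesssim\teta_k+\|r_k\|_0$. These two bounds imply
(\ref{pert1}) and the last assertion. For $\U\subset\T_k\setminus\G_J$,
Corollary~\ref{cor-coarse} gives
$\eta(P_kKr_k,r_k;\U)\le Cq^J\Lambda\eta_k$. Choosing $J$ large proves
(\ref{pert2}).
\end{proof}

\subsection{Convergence}

We call step $k$ \emph{exceptional} if $\M_k\cap\G_J\ne\emptyset$, and
\emph{regular} otherwise. A simplex is marked at most once. Hence there are at
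most $m_0=\#\G_J$ exceptional steps.

\begin{theorem}\label{thm-conv}
Assume (\ref{A}). There is $\xi\in(0,1)$ such that
\begin{equation}\label{linear}
\teta_{k+i}\lesssim\xi^i\,\teta_k\qquad\forall i,k\ge0 .
\end{equation}
Moreover, $\|u-u_k\|_a\lesssim\eta_k\simeq\teta_k$ at every regular step, and
at every step if (\ref{B}) holds.
\end{theorem}

\begin{proof}
At a regular step, (\ref{pert2}) with $\U=\M_k$ and (\ref{pert1}) give
\[
\teta_k\ge\teta_k(\M_k)\ge\frac\theta2\,\eta_k\ge\frac\theta{2C_1}\,\teta_k .
\]
With Lemma~\ref{lem-pert} this proves the second assertion. It also shows that
Theorem~\ref{thm-known} applies with $\tilde\theta=\theta/(2C_1)$, so that
$\Delta(\T_{k+1})\le\xi^2\Delta(\T_k)$. At an exceptional step we have
$\Delta(\T_{k+1})\le C_{\rm mon}^2\Delta(\T_k)$. Therefore
\[
\Delta(\T_{k+i})\le(C_{\rm mon}/\xi)^{2m_0}\,\xi^{2i}\,\Delta(\T_k).
\]
Since $\Delta(\T)\simeq\teta^2(\T)$, this is (\ref{linear}).
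\end{proof}

\subsection{Complexity}

The next lemma bounds the total number of elements marked before the accuracy
of a competing mesh is reached.

\begin{lemma}\label{lem-card}
Assume (\ref{A}). There is $\kappa_0>0$ such that, for all
$\T_*\in\mathbb T$ and $N\ge0$,
\[
\teta(\T_*)<\kappa_0\teta_N\quad\Longrightarrow\quad
\#\T_N-\#\T_0\lesssim\#\T_*-\#\T_0 .
\]
\end{lemma}

\begin{proof}
Set
\[
\delta=\frac{\vartheta}{4C_1},\qquad
\kappa=\frac{\delta}{2C_{\rm mon}C_\wedge},\qquad
\kappa_0=\frac{\kappa}{C_{\rm mon}} .
\]
By (\ref{linear}) there is $m\ge1$, depending only on the constants, such that
$\teta_{k+m}\le\kappa\teta_k$ for all $k$. Let $k<N$. Then
$\teta(\T_*)<\kappa\teta_k$ by (\ref{known}), and in particular $\teta_k>0$. We
compare $\T_k$ with its refinement
\[
\hat\T_k=\T_k\vee(\T_{k+m}\wedge\T_*).
\]
By (\ref{known}) and Lemma~\ref{lem-meet},
\[
\teta(\hat\T_k)\le C_{\rm mon}C_\wedge\big(\teta_{k+m}+\teta(\T_*)\big)
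\le\delta\,\teta_k .
\]
As $\delta<1$, the set
\[
\R_k=\T_k\setminus\hat\T_k=\T_k\cap\B(\T_{k+m})\cap\B(\T_*)
\]
is not empty. Theorem~\ref{thm-conc} and (\ref{pert1}) provide
$\cS\subset\T_k$ with
\[
\#\cS\lesssim\#\R_k,\qquad
\teta_k(\T_k\setminus\cS)\le2\delta\,\teta_k\le\tfrac12\vartheta\,\eta_k .
\]
Let $\cS'=\cS\cup(\T_k\cap\G_J)$. By (\ref{pert2}),
$\eta_k(\T_k\setminus\cS')\le\vartheta\eta_k$, which means that
$\eta_k(\cS')\ge\theta\eta_k$. The marking rule now gives
\begin{equation}\label{marked}
\#\M_k\le C_{\rm mark}(\#\cS+m_0)\lesssim\#\R_k .
\end{equation}

Suppose that $\tau\in\R_k$. Then $\tau\in\B(\T_*)$, and the algorithm bisects
$\tau$ in a unique step $k_\tau$, which satisfies $k\le k_\tau<k+m$. So each
$\tau\in\B(\T_*)$ belongs to at most $m$ of the sets $\R_k$. By (R3) and
(\ref{marked}),
\[
\#\T_N-\#\T_0\lesssim\sum_{k<N}\#\R_k\le m\,\#\B(\T_*)=m\,(\#\T_*-\#\T_0).
\qedhere
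\]
\end{proof}

We can now prove the main result.

\begin{theorem}[Instance optimality]\label{thm-main}
Let $\theta\in(0,1)$ be arbitrary and assume (\ref{A}). There is a constant
$C_{\rm opt}$, depending only on $\Omega$, $\T_0$, $\mathbf A$, $n$, $b$,
$\theta$, $C_{\rm mark}$ and $\Lambda$, with the following property. If
$\T\in\mathbb T$ and $\#\T_k\ge C_{\rm opt}\#\T$, then
\begin{equation}\label{main1}
\E(\T_k)\le\E(\T).
\end{equation}
If moreover step $k$ is regular, or (\ref{B}) holds, then
\begin{equation}\label{main2}
\|u-u_k\|_a^2+\eta_k^2\le
\inf_{v\in S(\T)}\big(\|u-v\|_a^2+\osc^2(v,g;\T)\big).
\end{equation}
\end{theorem}

\begin{proof}
Any $\T\in\mathbb T$ can be reached from $\T_0$ by marking at most
$\#\T-\#\T_0$ elements, one at a time. Hence (R3) implies
$\#\REF(\T,\T)\lesssim\#\T$. Let $\varepsilon>0$. We refine $\T$ a fixed number
of times with all elements marked. By Theorem~\ref{thm-known} with
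$\tilde\theta=1$, we obtain a mesh $\T_*$ with
\[
\teta(\T_*)\le\varepsilon\kappa_0\,\teta(\T),\qquad
\#\T_*\le C(\varepsilon)\,\#\T .
\]
If $\teta_k>\varepsilon\teta(\T)$, then Lemma~\ref{lem-card} gives
$\#\T_k\le C'(\varepsilon)\#\T$. So $\#\T_k>C'(\varepsilon)\#\T$ implies
$\teta_k\le\varepsilon\teta(\T)\lesssim\varepsilon\E(\T)$. The left-hand side of
(\ref{main1}) is $\lesssim\teta_k$ by (\ref{known}), and that of (\ref{main2})
is $\lesssim\teta_k^2$ by Theorem~\ref{thm-conv}. It remains to fix
$\varepsilon$ small enough.
\end{proof}

Optimal rates are a special case. Suppose that, for some $s>0$,
\[
|u|_s=\sup_{N\ge0}\ (N+1)^s\min_{\#\T-\#\T_0\le N}\E(\T)<\infty .
\]
Take for $\T$ the best mesh with at most $\#\T_k/C_{\rm opt}$ elements, or use
(\ref{known}) if $\#\T_k<2C_{\rm opt}\#\T_0$. At the steps covered by
(\ref{main2}) this gives
\[
\|u-u_k\|_a+\eta_k\le C(s)\,|u|_s\,(\#\T_k)^{-s}.
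\]
This is the estimate of \cite[Theorem 3.4]{HZ}, now without conditions on
$\theta$ or on the initial mesh size. The range of $\theta$ cannot be enlarged,
since $\theta=1$ marks every element with a nonzero indicator.

\begin{remark}\label{rem-extra}
Suppose that $\M_k$ always contains an element of lowest generation in $\T_k$;
a similar device is used in \cite{BHP}. Adding such an element to a D\"orfler
set at most doubles $C_{\rm mark}$. Every step is then exceptional until
$\T_k\cap\G_J=\emptyset$, and none is afterwards. So exceptional steps have
$k<m_0$, and $\#\T_k$ is bounded for them by (R3). After enlarging
$C_{\rm opt}$, (\ref{main2}) holds without exception under (\ref{A}) alone.
\end{remark}

\begin{remark}
We used only two properties of the marking: $\eta_k(\M_k)\ge\theta\eta_k$, and
$\#\M_k\le C_{\rm mark}\#\cS$ whenever
$\eta_k(\T_k\setminus\cS)\le\vartheta\eta_k$. Any two positive numbers
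$\theta$ and $\vartheta$ would do. The results therefore hold for all
indicators that are elementwise equivalent to ours, such as those of \cite{HZ},
which are weighted by diameters.
\end{remark}

\begin{remark}
Hypothesis (\ref{A}) enters only through Lemma~\ref{lem-pert}. By (E1), the
bounds (\ref{pert1}) and (\ref{pert2}) remain true for any $u_k\in S(\T_k)$ for
which some $r_k\in L^2(\Omega)$ satisfies $\|r_k\|_0\le\Lambda\eta_k$ and
\[
\|P_k(u-Kr_k)-u_k\|_a+\|h_k(g-g_k-r_k)\|_0\le\varepsilon\eta_k .
\]
Here $h_k$ is the mesh size function, and $\varepsilon$ is small depending on
$\theta$. The choice $r_k=g-g_k$ allows inexact solvers. With $r_k=V(u_k-u)$
the two terms are $\|P_kK(\ell u-\ell_ku_k)\|_a$ and
$\|h_k(\ell u-\ell_ku_k)\|_0$, which are the quantities treated as small in
\cite{HZ}.
\end{remark}

\section{Applications}

We verify (\ref{A}) for the three problems of \cite{HZ}. In each case we start
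from the upper bound in (\ref{known}) for the source $g_k$, namely
\begin{equation}\label{residual}
\|Kg_k-u_k\|_a\lesssim\eta_k .
\end{equation}
Constants may now depend on the lower order terms as well.

\subsection{A nonsymmetric, possibly indefinite problem}

Let $\mathbf b\in[L^\infty(\Omega)]^d$, $c\in L^\infty(\Omega)$ and
$f\in L^2(\Omega)$, and consider
\[
Lu+\mathbf b\cdot\nabla u+cu=f\ \text{ in }\Omega,\qquad
u=0\ \text{ on }\partial\Omega .
\]
We assume only that the solution is unique. Take
$Vv=\mathbf b\cdot\nabla v+cv$ and $\ell u=\ell_ku_k=f$. By the Fredholm
alternative, $I+KV$ has a bounded inverse on $H^1_0(\Omega)$. Since
$(I+KV)(u-u_k)=Kg_k-u_k$, we get from (\ref{residual}) that
\[
\|g-g_k\|_0\lesssim\|u-u_k\|_a\lesssim\eta_k .
\]
Thus (\ref{A}) holds, and Theorems~\ref{thm-conv} and \ref{thm-main} apply with
constants independent of $f$. If the bilinear form is coercive, C\'ea's lemma
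gives (\ref{B}), and no step is excluded. In particular, for Poisson's equation
with $f$ piecewise polynomial of degree $n-1$ on $\T_0$, the oscillation
vanishes and (\ref{main2}) compares energy errors alone.

In the indefinite case the Galerkin matrix can be singular. We then mark a
single element of lowest generation and proceed. To justify this, suppose that
$\T_k\cap\G_J=\emptyset$ and that $z\in S(\T_k)$ is in the kernel, so that
$z=P_kK(-Vz)$. As above, and by Corollary~\ref{cor-coarse},
\[
\|z\|_a\lesssim\|z+KVz\|_a\lesssim\eta(z,-Vz;\T_k)\lesssim q^J\|z\|_a .
\]
After enlarging $J$, this forces $z=0$. Singular steps are therefore
exceptional. At such a step the proofs need only (\ref{known}) and the bound
$\#\M_k\lesssim\#\R_k$, which is trivial because $\#\M_k=1$. So both theorems
remain valid.

\subsection{A semilinear problem}

Consider $Lu+f(x,u)=0$ with $u\in H^1_0(\Omega)$. Let $f$ be measurable in $x$
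and continuously differentiable in $y$, with $f(\cdot,0)\in L^2(\Omega)$ and
\[
|\partial_yf(x,y)|\le C(1+|y|^p),\qquad p>0,\quad p(d-2)\le2 .
\]
By the Sobolev embedding, $F(v)=f(\cdot,v)$ is Fr\'echet differentiable from
$H^1_0(\Omega)$ to $L^2(\Omega)$ and Lipschitz on bounded sets. Take $V=0$ and
$\ell=\ell_k=-F$. Since there may be several solutions, we must specify which
one is approximated. We assume that the discrete solutions $u_k$ lie in a
closed bounded set $U\subset H^1_0(\Omega)$ that contains exactly one solution
$u$, and that $L+\partial_yf(\cdot,u):H^1_0(\Omega)\to H^{-1}(\Omega)$ is an
isomorphism. The set $U$ need not be small.

Let $G(v)=v+KF(v)$. We claim that
\begin{equation}\label{nonlin}
\|v-u\|_a\le C_U\|G(v)\|_a\qquad\forall v\in U .
\end{equation}
For $v$ near $u$ this holds because $G'(u)$ is invertible. On the rest of $U$,
$\|G(v)\|_a$ is bounded away from zero. Otherwise there would be a sequence in
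this part of $U$ with $G(v_i)\to0$, and by the compactness of $K$ a subsequence
would converge to a second solution in $U$. This proves (\ref{nonlin}).

As $G(u_k)=u_k-Kg_k$, hypothesis (\ref{A}) follows from (\ref{nonlin}),
(\ref{residual}) and the Lipschitz continuity of $F$ on $U$. If
$\partial_yf\ge0$, the assumptions hold automatically with $U$ the ball of
radius $\|KF(0)\|_a$, and C\'ea's lemma for monotone operators gives (\ref{B}).
This covers, for example, $-\Delta u+u^3=f$ in three dimensions. If $f$ is
smooth and $U$ is also bounded in $L^\infty(\Omega)$, as in \cite{HZ}, the
growth condition can be dropped by modifying $f$ for large $|y|$.

\subsection{An eigenvalue problem with an unbounded potential}

Let $d=3$ and $V=V_0-\sum_jZ_j|x-x_j|^{-1}$, where the sum is finite and
$V_0\in L^\infty(\Omega)$. By Hardy's inequality, multiplication by $V$ is
bounded from $H^1_0(\Omega)$ to $L^2(\Omega)$. Consider
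\[
Lu+Vu=\lambda u,\qquad u\in H^1_0(\Omega),\qquad\|u\|_0=1 .
\]
Fix $i\le\dim S(\T_0)$. Let $(\lambda_k,u_k)$ be the $i$th discrete eigenpair,
with $\|u_k\|_0=1$, so that $g_k=(\lambda_k-V)u_k$. If the algorithm stops, it
has found an exact eigenpair by (\ref{residual}). Suppose that it does not.

By the min-max principle, $\lambda_k$ decreases to a finite limit $\lambda$. It
follows that $\|u_k\|_a$ and $\|g_k\|_0$ are bounded. For each $j$ we have
$\M_k\cap\G_j=\emptyset$ for all large $k$, and then Corollary~\ref{cor-coarse}
gives
\[
\theta\eta_k\le\eta_k(\T_k\setminus\G_j)\lesssim q^j\|g_k\|_0 .
\]
Hence $\eta_k\to0$. By (\ref{residual}) and the compactness of $K$, a
subsequence of $(u_k)$ converges to an eigenfunction for $\lambda$. Convergence
from coarse meshes was first studied in \cite{GMZ}. As there, we do not claim
that $\lambda$ is the $i$th eigenvalue unless $\T_0$ is fine.

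Assume that $\lambda$ is simple, with normalized eigenfunction $u$. Let $I$ be a
compact interval that contains $\lambda$ in its interior and no other
eigenvalue. We choose the sign of $u_k$, which does not affect the indicators,
so that $u_k=\alpha u+w$ with $\alpha\in[0,1]$ and $(w,u)=0$. The function
$\rho_k=u_k-Kg_k$ satisfies
\[
a(\rho_k,u)=\alpha(\lambda-\lambda_k),\qquad
a(\rho_k,v)=a(w,v)+((V-\lambda_k)w,v)\quad\text{if }(v,u)=0 .
\]
For $\lambda_k\in I$, the last form is uniformly inf-sup stable on
$\{v\in H^1_0(\Omega):(v,u)=0\}$. So (\ref{residual}) yields
$\|w\|_a+\alpha|\lambda-\lambda_k|\lesssim\eta_k$. Since
$1-\alpha\le1-\alpha^2=\|w\|_0^2\le\|w\|_0$, we conclude that
\[
\|g-g_k\|_0\lesssim\|u-u_k\|_a+|\lambda-\lambda_k|\lesssim\eta_k .
\]
Only finitely many steps have $\lambda_k\notin I$, and $\eta_k>0$ at each of
them. Thus (\ref{A}) holds with a constant that depends on $V$, $I$ and these
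initial steps, and Theorems~\ref{thm-conv} and \ref{thm-main} apply.

\subsection{Maximum marking}

The counting in Lemma~\ref{lem-card} is not tied to D\"orfler marking. Consider
$-\Delta u=f$ with $n=1$ in any dimension. Fix $\mu\in(0,1]$ and let
\[
\M_k=\{\tau\in\T_k:\eta_k(\{\tau\})\ge\mu t_k\},\qquad
t_k=\max_{\tau\in\T_k}\eta_k(\{\tau\}).
\]
Following Li \cite{Li}, take $b$ so large that every side of a marked element
receives a vertex in its interior. The quantity
\[
E(\T)=\|u-P_\T u\|_a^2+\sum_{\tau\in\T}h_\tau^2\|f\|_{0,\tau}^2\simeq\teta^2(\T)
\]
does not increase under refinement. With $E_k=E(\T_k)$, it satisfies the
discrete efficiency estimate $\eta_k^2(\M_k)\lesssim E_k-E_{k+1}$
\cite[Section 4]{Li}. Li deduced optimal rates from this. We obtain instance
optimality.

\begin{theorem}
For this algorithm there is a constant $C$, independent of $f$, such that
(\ref{main2}) holds whenever $\#\T_k\ge C\,\#\T$.
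\end{theorem}

\begin{proof}
Let $E_k>0$ and $\hat\T\succeq\T_k$ with $E(\hat\T)\le E_k/2$. By (E3),
\[
E_k\lesssim E_k-E(\hat\T)\lesssim\eta_k^2(\T_k\setminus\hat\T)
\le t_k^2\,\#(\T_k\setminus\hat\T).
\]
As in \cite{Li}, we combine this with $\mu^2t_k^2\#\M_k\lesssim E_k-E_{k+1}$ to
get
\begin{equation}\label{maxmark}
\#\M_k\lesssim\#(\T_k\setminus\hat\T)\,\frac{E_k-E_{k+1}}{E_k}.
\end{equation}
It follows that $E_k\to0$. Otherwise we could take $\hat\T=\T_k\vee\T'$ with a
fixed fine mesh $\T'$, and the right-hand side would tend to zero although
$\#\M_k\ge1$.

Let $\kappa\in(0,1)$ be small and suppose that $E(\T_*)<\kappa E_N$. For $k<N$,
let $k'$ be the first index with $E_{k'}\le\kappa E_k$, and put
$\hat\T_k=\T_k\vee(\T_{k'}\wedge\T_*)$. By Lemma~\ref{lem-meet} we can fix
$\kappa$ so that $E(\hat\T_k)\le E_k/2$. If $\tau\in\T_k\setminus\hat\T_k$, then
$\tau\in\B(\T_*)$, and the step $k_\tau$ in which $\tau$ is bisected satisfies
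$k\le k_\tau<k'$. Hence $E_{k_\tau}\le E_k<E_{k_\tau}/\kappa$. For fixed $\tau$,
the sum of $(E_k-E_{k+1})/E_k$ over these $k$ is therefore at most $1/\kappa$.
Summing (\ref{maxmark}) and using (R3), we find
$\#\T_N-\#\T_0\lesssim\#\T_*-\#\T_0$. This is the conclusion of
Lemma~\ref{lem-card}, and the proof of Theorem~\ref{thm-main} applies unchanged.
\end{proof}

We do not know whether maximum marking remains instance optimal with one
bisection per marked element. For D\"orfler marking, Theorem~\ref{thm-main}
allows $b=1$.

\end{document}
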